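\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\osc}{osc}

\title[De Giorgi and Liouville theorems in periodic media]{De Giorgi and Liouville theorems for fractional powers of periodic elliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 35R11, 35B53; Secondary: 35B27, 49Q05}
\keywords{Aubry-Mather theory, plane-like minimizers, De Giorgi conjecture, comparison principle, fractional powers of elliptic operators}

\begin{document}

\begin{abstract}
We study the entire minimizers of $\frac12\langle u,A^\alpha u\rangle+\int V(x,u)\,dx$, where $A$ is a periodic elliptic operator, $V$ is periodic in $x$, and $0<\alpha<1$.

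For $\alpha=1/2$ and a double-well potential we prove that, up to dimension seven, every non-constant minimizer between the wells has its interface in a slab and increases under an open half-space of lattice translations. This extends Savin's theorem on the De Giorgi conjecture to periodic media, with no smallness assumption.

For every $\alpha\in(0,1)$, every dimension $d\ge2$ and every $V$ periodic in $u$, we prove that all minimizers are plane-like, and that those with a given non-resonant frequency are totally ordered. As an application we obtain Birkhoff minimizers of all frequencies, which settles a problem left open by Blass, de la Llave and Valdinoci.
\end{abstract}

\maketitle

\section{Introduction}
Aubry-Mather theory for partial differential equations constructs minimizers that stay close to a plane. In this paper we prove converse statements, namely that there are no other minimizers, for functionals of the form
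\begin{equation}\label{eqn:S}
S_\alpha(u)=\frac12\langle u,A^\alpha u\rangle_{L^2}+\int_{\R^d}V(x,u)\,dx,\qquad 0<\alpha<1,\quad d\ge2 .
\end{equation}
Here $Au=-\operatorname{div}(a(x)\nabla u)$, and the matrix $a$ is smooth, symmetric, uniformly elliptic and $\Z^d$-periodic. The potential $V(x,y)$ is $C^2$ and $\Z^d$-periodic in $x$. We write $V_2,V_{22}$ for its derivatives in $y$, and we assume that $V,V_2,V_{22}$ are bounded.

The results are stated in Section \ref{sec:main}, and the known facts that we need are listed in Section \ref{sec:prelim}. Section \ref{sec:comp} contains a comparison principle for pairs of minimizers. From it we derive the two main theorems in Sections \ref{sec:dg} and \ref{sec:liou}. The existence of minimizers with a prescribed frequency is proved in Section \ref{sec:app}.

\subsection{Earlier work}
A function $u$ is \emph{Birkhoff} if $u(\cdot+k)-l-u$ does not change sign, for each $(k,l)\in\Z^d\times\Z$. For $\alpha=1$ and $V$ periodic in $y$, Moser \cite{Moser} showed that each Birkhoff minimizer is at bounded distance from a linear function $\omega\cdot x$, and that every frequency $\omega$ occurs. Less is known about minimizers that are not assumed to be Birkhoff. Bangert \cite{Bangert89} recovered the Birkhoff property from the boundedness of $u-\omega\cdot x$ when $\omega$ is non-resonant, and asked about the resonant case. Liouville theorems which give this boundedness were proved under additional structural hypotheses in \cite{AL,MS}.

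At $\omega=0$, Bangert's question is a periodic version of the De Giorgi conjecture, see \cite{JGV}. In a homogeneous medium, Savin proved that minimizing phase transitions are one-dimensional for $d\le7$, both for $\alpha=1$ \cite{Savin09} and for $\alpha=1/2$ \cite{SavinII}. See \cite{DSV} for $\alpha<1/2$, the preprint \cite{Stable} for stable solutions, and \cite{LWW} for a counterexample with $\alpha=1$, $d=8$. In periodic media, interfaces contained in a slab have been constructed in every direction \cite{CdlL,V04,CV17,CV18}. We know of no published result for $d\ge3$ showing that all minimizing interfaces in a general periodic medium are of this kind.

Pseudo-differential equations were brought into the theory by de la Llave and Valdinoci \cite{dlLV}. For \eqref{eqn:S}, Blass, de la Llave and Valdinoci \cite{BLV} showed that a Sobolev gradient flow yields Birkhoff solutions of rational frequency. In their final remark they left the irrational case open, for lack of an oscillation lemma.

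\subsection{Fractional powers of $A$}
Let $p_t(x,y)$ be the heat kernel of $A$. The bilinear form of $A^\alpha$ is
\[
\E(v,\varphi)=\frac12\iint\big(v(x)-v(y)\big)\big(\varphi(x)-\varphi(y)\big)K(x,y)\,dx\,dy,
\]
where $K(x,y)=\frac{\alpha}{\Gamma(1-\alpha)}\int_0^\infty p_t(x,y)t^{-1-\alpha}dt$. This kernel is symmetric, and $K(x+k,y+k)=K(x,y)$ for $k\in\Z^d$. Integrating Aronson's two-sided Gaussian bounds \cite{Aronson} gives
\begin{equation}\label{eqn:K1}
c|z|^{-d-2\alpha}\le K(x,x+z)\le C|z|^{-d-2\alpha}.
\end{equation}
Let $\hat a$ be the homogenized matrix and $\hat p_t$ its heat kernel. By \cite[Theorem 1.1]{GS}, $|p_t-\hat p_t|\le Ct^{-(d+1)/2}e^{-c|x-y|^2/t}$. Hence, for some $\kappa>0$,
\begin{equation}\label{eqn:K2}
\big|K(x,x+z)-\kappa\,(z\cdot\hat a^{-1}z)^{-(d+2\alpha)/2}\big|\le C|z|^{-d-2\alpha-1}.
\end{equation}

\subsection{Minimizers}
A \emph{test function} is a compactly supported element of $H^\alpha(\R^d)$. The natural space of functions $v$ for which $\E(v,\varphi)$ converges for all test functions is
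\[
\X=\Big\{v\in H^\alpha_{loc}(\R^d):\ \int|v(x)|(1+|x|)^{-d-2\alpha}dx<\infty\Big\}.
\]
For $\alpha\le1/2$ it contains no non-zero linear function, so we enlarge it. Let $\ell_\omega$ be the solution of $A\ell_\omega=0$ for which $\ell_\omega-\omega\cdot x$ is periodic with mean zero. For $u=\ell_\omega+v$ with $v\in\X$ we put $\E(u,\varphi)=\E(v,\varphi)$. This is unambiguous. If $\alpha\le1/2$ the decomposition is unique. If $\alpha>1/2$, then $\ell_\omega\in\X$, and $\E(\ell_\omega,\varphi)=0$ follows from $e^{-tA}\ell_\omega=\ell_\omega$ and Fubini's theorem.

\begin{defn}
A function $u=\ell_\omega+v$, with $\omega\in\R^d$ and $v\in\X$, is a \emph{minimizer} if for every test function $\varphi$
\begin{equation}\label{eqn:min}
\E(u,\varphi)+\frac12\E(\varphi,\varphi)+\int\big(V(x,u+\varphi)-V(x,u)\big)\,dx\ge0 .
\end{equation}
\end{defn}
For bounded $u$ this is the usual notion of a class A minimizer. Minimizers solve $A^\alpha u+V_2(x,u)=0$ weakly, and their translates by $\Z^d$ are again minimizers.

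\section{Main results}\label{sec:main}
We call $V$ a \emph{double-well potential} if $V\ge0$ and, for all $x$,
\[
V(x,0)=V(x,1)=0,\qquad V(x,\cdot)>0\text{ on }(0,1),\qquad V_{22}(x,0),\,V_{22}(x,1)>0 .
\]

\begin{thm}\label{thm:1}
Let $\alpha=1/2$ and $d\le7$, and let $V$ be a double-well potential. Let $u:\R^d\to[0,1]$ be a minimizer other than the constants $0$ and $1$. Then there is $\nu\neq0$ such that
\[
u(x+k)\ge u(x)\qquad\text{for all $x\in\R^d$ and all $k\in\Z^d$ with $k\cdot\nu>0$.}
\]
Moreover $u(x)\to1$ as $x\cdot\nu\to+\infty$ and $u(x)\to0$ as $x\cdot\nu\to-\infty$, uniformly. In particular, for every $t>0$ the set $\{t\le u\le1-t\}$ lies between two hyperplanes orthogonal to $\nu$.
\end{thm}

Only the values of $V$ for $y\in[0,1]$ matter here, so the theorem covers the Allen-Cahn and Peierls-Nabarro potentials with arbitrary positive $C^2$ periodic weights. If $a$ and $V$ do not depend on $x$, it applies to all the lattices $\frac1n\Z^d$ and gives the one-dimensional symmetry proved in \cite{SavinII}.

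\begin{thm}\label{thm:2}
Let $0<\alpha<1$ and let $V(x,y+1)=V(x,y)$. Every minimizer $u$ has a frequency $\omega\in\R^d$ with the following properties.
\begin{enumerate}
\item[(i)] $\osc_{\R^d}(u-\ell_\omega)\le M_0$, where $M_0$ depends only on $a$, $\alpha$ and $V$.
\item[(ii)] For $(k,l)\in\Z^d\times\Z$ we have $u(\cdot+k)-l\le u$ if $\omega\cdot k<l$, and $u(\cdot+k)-l\ge u$ if $\omega\cdot k>l$.
\item[(iii)] Suppose that $\omega$ is non-resonant, that is, $\omega\cdot k\notin\Z$ for $k\in\Z^d\setminus\{0\}$. Then $u$ is Birkhoff, and the set of all minimizers of frequency $\omega$ is totally ordered.
\end{enumerate}
\end{thm}

\begin{rem}
Theorem \ref{thm:2} assumes no growth condition beyond the one that gives a meaning to $A^\alpha u$. For $\alpha>1/2$ this allows superlinear growth. Neither theorem makes a claim about the resonant translations, those with $k\cdot\nu=0$ or $\omega\cdot k=l$, and the local case $\alpha=1$ is not treated. The bound $d\le7$ enters only through Simons' theorem.
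\end{rem}

The plan of the proofs is as follows. When two minimizers $u,u'$ cross, exchanging them for their minimum and maximum saves an amount of energy that is linear in $(u-u')_+$. We show that the cost of localizing the exchange is also linear in $(u-u')_+$, with a small coefficient. Therefore $u\le u'$ as soon as a definite amount of $(u-u')_-$ is found near each point where $u>u'$.

For Theorem \ref{thm:1} we use that, when $\alpha=1/2$, the leading term of the energy in $B_r$ is $\log r$ times a Euclidean perimeter. So the interface is flat at each large scale $r$, up to a negative power of $\log r$. These errors are not summable over dyadic scales, and the normal could in principle rotate. The comparison principle lets us pass from the scale $R$ to $\sqrt R$ in only $O(\log\log R)$ steps, which rules this out.

For Theorem \ref{thm:2} we use that a bounded potential moves a minimizer by $O(r^\alpha)=o(r)$ at scale $r$. This provides a frequency, uniformly in space, and the comparison principle does the rest.

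\section{Preliminaries}\label{sec:prelim}
We write $D_zf=f(\cdot+z)-f$, $f_\pm=\max(\pm f,0)$ and $Q=[0,1]^d$. The positive constants $c,C$ may change from line to line.

\subsection{Interior estimates}
Put
\[
T_{x,r}(v)=r^{2\alpha}\int|v(y)|\,(r+|y-x|)^{-d-2\alpha}\,dy .
\]
If $v\in\X$ and $A^\alpha v=f$ weakly in $B_r(x)$, then
\begin{equation}\label{eqn:reg}
\sup_{B_{r/2}(x)}|v|+r^\gamma[v]_{C^\gamma(B_{r/2}(x))}\le C\big(T_{x,r}(v)+r^{2\alpha}\|f\|_{L^\infty}\big),
\end{equation}
where $\gamma>0$ and $C$ depend only on $d$, $\alpha$ and the constants in \eqref{eqn:K1}, see \cite{Kassmann,DKP,Cozzi}. We may assume $\gamma<1-\alpha$. When $f=0$ we say that $v$ is \emph{harmonic} in $B_r(x)$. By \eqref{eqn:reg}, minimizers are continuous, and bounded minimizers are uniformly continuous.

\subsection{Energy and density estimates}
Let $\alpha=1/2$, let $V$ be a double-well potential, and let $u:\R^d\to[0,1]$ be a minimizer. Choose $\delta_0\in(0,1/2)$ and $c_0>0$ so that $V_{22}(x,y)\ge c_0$ for $y\in[0,\delta_0]\cup[1-\delta_0,1]$, and set
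\[
\Sigma=\{\delta_0\le u\le1-\delta_0\}.
\]
The following estimates, due to Savin and Valdinoci in the homogeneous case, hold for kernels satisfying \eqref{eqn:K1} by \cite[Proposition 3.1]{CV17} and \cite[Theorem 1.12]{CV18}. For every ball $B$ of radius $r\ge3$,
\begin{equation}\label{eqn:energy}
\iint_{B\times B}|u(x)-u(y)|^2K\,dx\,dy+\int_BV(x,u)\,dx\le Cr^{d-1}\log r .
\end{equation}
There is $R_0$ such that, for $x\in\Sigma$ and $r\ge R_0$,
\begin{equation}\label{eqn:density}
\int_{B_r(x)}u\ge cr^d\qquad\text{and}\qquad\int_{B_r(x)}(1-u)\ge cr^d .
\end{equation}

\subsection{Almost minimal sets}\label{sec:sets}
Let $P$ denote the perimeter. A set $G$ is a \emph{$\Lambda$-minimizer} in a ball $B$ if $P(G;B)\le P(G';B)+\Lambda|G\triangle G'|$ whenever $G\triangle G'\Subset B$. We use three classical facts, see \cite[Chapters 21--26]{Maggi} and \cite[Chapter 17]{Giusti}.
\begin{enumerate}
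\item[(a)] If $\Lambda_j\to0$, a sequence of $\Lambda_j$-minimizers in balls that exhaust $\R^d$ has a subsequence converging in $L^1_{loc}$ to a perimeter minimizer in $\R^d$.
\item[(b)] (Simons) For $d\le7$, the non-trivial perimeter minimizers in $\R^d$ are half-spaces.
\item[(c)] Let $G$ be a $\Lambda$-minimizer in $B_{1/2}$. If $\Lambda$ and the $L^1(B_{1/2})$ distance from $G$ to $\{y_d>0\}$ are small, then in $\{|y'|<1/4,\ |y_d|<1/4\}$ we have $G=\{y_d>g(y')\}$, with $|g|\le1/8$ and $\|g\|_{C^{1,1/4}}\le1$. In the weak sense,
\[
\big|\operatorname{div}\big(\nabla g/\sqrt{1+|\nabla g|^2}\big)\big|\le\Lambda .
\]
\end{enumerate}

\section{A comparison principle for minimizers}\label{sec:comp}
Let $u,u'$ be minimizers such that $w=u-u'$ is bounded. Let $m(x)$ be the minimum of $V_{22}(x,\cdot)$ between $u'(x)$ and $u(x)$. For $\tau\ge0$ define
\[
N_\tau(x)=\int w_-(y)K(x,y)\,dy+\tau\,m(x).
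\]
The interaction between a positive and a negative part, which $N_\tau$ measures, was exploited for regularity in \cite{CCV,Cozzi}, and for comparing a set with its translates in \cite{SVcones,CSV}.

\begin{prop}\label{prop:comp}
For $x_0\in\R^d$ and $\rho\ge2$ there is a weight $\zeta$, with $e^{-1}\le\zeta(x)e^{|x-x_0|/\rho}\le1$, such that
\begin{equation}\label{eqn:comp}
\int\zeta\,(w-\tau)_+\big(N_\tau-\epsilon(\rho)\|w\|_{L^\infty}\big)\,dx\le0 .
\end{equation}
Here $\epsilon(\rho)$ depends only on $\rho,a,\alpha,V$, and it tends to $0$ as $\rho\to\infty$. For $\alpha=1/2$ we have $\epsilon(\rho)\le C\rho^{-1}\log\rho$.
\end{prop}

\begin{proof}
To lighten the notation take $x_0=0$. Let $g=(w-\tau)_+$, and for $t>0$ put
\[
\psi(x)=\frac\pi2\min\big(1,(t-|x|)_+\big),\qquad\eta=\sin^2\psi,\qquad\varphi=\eta g .
\]
We add \eqref{eqn:min} for the pair $(u,-\varphi)$ to \eqref{eqn:min} for $(u',\varphi)$. This gives
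\[
\E(w,\varphi)-\E(\varphi,\varphi)\le-\int\!\!\int_0^{\varphi}\!\!\int_0^{w-\varphi}V_{22}(x,u'+s+s')\,ds'\,ds\,dx\le-\int m\,\varphi\,(w-\varphi).
\]
Where $\varphi>0$ we have $w-\varphi=\tau+(1-\eta)g$. Since $\varphi\,(w-\tau)_-=0$ and $(w-\tau)_-\ge w_-$,
\[
\E(w,\varphi)=\E(g,\varphi)-\E\big((w-\tau)_-,\varphi\big)\ge\E(g,\varphi)+\iint\varphi(x)w_-(y)K\,dx\,dy .
\]
Therefore
\[
\int\eta gN_\tau\le-\E\big((1-\eta)g,\eta g\big)+C\int\eta(1-\eta)g^2 .
\]
Write $s_x,c_x,g_x$ for $\sin\psi(x),\cos\psi(x),g(x)$. Then
\[
-(c_x^2g_x-c_y^2g_y)(s_x^2g_x-s_y^2g_y)=g_xg_y(s_xc_y-s_yc_x)^2-(s_xc_xg_x-s_yc_yg_y)^2 .
\]
We drop the last square and use the symmetry of $K$ to obtain
\begin{equation}\label{eqn:fixedt}
\int\eta gN_\tau\le\|w\|_{L^\infty}\int g(x)\Big[\int_{|y|\ge|x|}\sin^2\big(\psi(x)-\psi(y)\big)K\,dy+C\one_{\{t-1<|x|<t\}}\Big]dx .
\end{equation}

Now integrate \eqref{eqn:fixedt} against the probability measure $\rho^{-1}e^{-t/\rho}dt$, and let $\zeta$ be the average of $\eta$. It has the stated bounds. Let $y=x+z$ with $|y|\ge|x|$. Then $\sin^2(\psi(x)-\psi(y))\le C\min(1,|z|^2)$, and this quantity vanishes unless $|x|<t<|x|+|z|+1$. That interval has measure at most $e\,\zeta(x)\min(1,(1+|z|)/\rho)$. So \eqref{eqn:comp} holds with
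\[
\epsilon(\rho)=\frac C\rho+C\int\min(1,|z|^2)\min\Big(1,\frac{1+|z|}{\rho}\Big)\frac{dz}{|z|^{d+2\alpha}}.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:comp}
{\rm(a)} If $\inf N_\tau>0$, then $w\le\tau$.

{\rm(b)} If $w_+\in L^1(\R^d)$, then $w$ does not change sign.
\end{cor}

\begin{proof}
For (a), take $\rho$ large in \eqref{eqn:comp}. For (b), take $\tau=0$ and let $\rho\to\infty$. Fatou's lemma gives $\iint w_+(x)w_-(y)K=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:dg}
In this section $\alpha=1/2$ and $u$ is as in Theorem \ref{thm:1}. After a linear change of variables, $\hat a$ is the identity. We keep the names $\Z^d$ and $Q$ for the images of the lattice and of its cell.

The set $\Sigma$ is not empty. Otherwise, say, $u<\delta_0$ everywhere. Taking the minimizer $u'=0$ we would have $N_\tau\ge c_0\tau$, and Corollary \ref{cor:comp} would give $u\le\tau$ for all $\tau>0$. The case $u>1-\delta_0$ is the same.

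\subsection{Approximation by almost minimal sets}
The next lemma is a quantitative form, in a periodic medium, of the $\Gamma$-convergence results in \cite{ABS,SVgamma}. The set $G$ is selected by penalization, in the spirit of \cite{CL}.

\begin{lem}\label{lem:approx}
Let $x_0\in\R^d$, let $r$ be large, and put $\Lambda=(\log r)^{-1/4}$. There is a $(\Lambda/r)$-minimizer $G$ in $B_{r/2}(x_0)$ such that
\[
\int_{B_{r/2}(x_0)}|u-\one_G|\le C\Lambda r^d .
\]
The constant $C$ and the lower bound on $r$ do not depend on $x_0$.
\end{lem}

\begin{proof}
Take $x_0$ as the origin. Put $\lambda=\log r$, $\chi(x)=\min(1,(2-|x|/r)_+)$,
\[
I(f)=\frac14\iint\min\big(\chi(x),\chi(y)\big)|f(x)-f(y)|^2K\,dx\,dy,\qquad\sigma=\frac\kappa4\int_{S^{d-1}}|e_1|\,de .
\]
Let $\varrho_h$ be a standard mollifier supported in $B_h$.

\smallskip
\emph{Step 1. There is a constant $M\ge\sigma$ such that, for every $G\subset B_{2r}$ of finite perimeter,}
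\begin{equation}\label{eqn:upper}
\frac{I(u)}\lambda\le\sigma\int\chi|D\one_G|+\frac Mr\int_{B_{2r}\setminus B_{r/2}}|u-\one_G|+\frac C\lambda\big(P(G)+r^{d-1}\log\lambda\big).
\end{equation}
Let $g=\one_G*\varrho_1$. Then
\begin{equation}\label{eqn:g}
\int|g-\one_G|\le CP(G),\qquad\int|D_zg|^2\le C\min(|z|^2,|z|)P(G).
\end{equation}
For $t\in(r,2r)$ let $\eta=\min(1,(t+1-|x|)_+)$ and $\tilde u=\eta g+(1-\eta)u$. Let $\mathcal D_t$ be the set of pairs $(x,y)$ with $|x|\le|y|$, $|x|<t+1$ and $|y|\ge t$. We compare $u$ with $\tilde u$ and discard some non-negative terms of the energy of $u$. This gives
\begin{multline*}
\frac14\iint_{B_t\times B_t}|u(x)-u(y)|^2K\le\frac14\iint_{B_t\times B_t}|g(x)-g(y)|^2K\\
+\frac12\iint_{\mathcal D_t}|\tilde u(x)-\tilde u(y)|^2K+\int_{B_{t+1}}V(x,\tilde u).
\end{multline*}
Since $V(x,g)\le C|g-\one_G|$, the last term is at most $C(P(G)+r^{d-1})$. We average over $t\in(r,2r)$. The first two terms become $I(u)$ and $I(g)$.

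In $I(g)$ write $y=x+z$. By \eqref{eqn:g}, the ranges $|z|\le1$ and $|z|\ge r$ contribute at most $C(P(G)+r^{d-1})$. For $1\le|z|\le r$ we use \eqref{eqn:K2} and
\[
\int\chi|D_zg|^2\le\int\chi|D_zg|\le\int\Big(\chi+\frac{1+|z|}r\Big)|z\cdot D\one_G| .
\]
We find $I(g)\le\sigma\lambda\int\chi|D\one_G|+C(P(G)+r^{d-1})$.

A pair $(x,x+z)$ belongs to $\mathcal D_t$ for a fraction at most $p(z)=\min(1,(1+|z|)/r)$ of the values of $t$. It never does so if $|x|\ge2r+1$, or if both $|x|<r/2$ and $|z|<r/2$. Moreover
\[
|D_z\tilde u(x)|^2\le3|D_zu(x)|^2+3|D_zg(x)|^2+3\min(1,|z|^2)\,|g(x)-u(x)| .
\]
The first term contributes at most $Cr^{d-1}\log\lambda$: use \eqref{eqn:energy} and $p\le2/\lambda$ for $|z|\le r/\lambda$, and $|D_zu|\le1$ for $|z|\ge r/\lambda$. By \eqref{eqn:g}, the second contributes at most $C(P(G)+r^{d-1})$. In the third, the integral in $z$ is at most $C\lambda/r$, and it is at most $C/r$ when $|x|<r/2$. Together with \eqref{eqn:g}, this proves \eqref{eqn:upper}.

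\smallskip
\emph{Step 2. Let $E=\{u>1/2\}$, $h=r/\lambda$ and $f=\one_E*\varrho_h$. Then}
\begin{gather}
\int_{B_{2r}}|\nabla f|\le Cr^{d-1},\qquad\sigma\int\chi|\nabla f|\le\frac{I(u)}\lambda+Cr^{d-1}\frac{\log\lambda}\lambda,\label{eqn:lower}\\
\int_{B_{2r}}\big(|u-\one_E|+|f-\one_E|\big)\le Cr^d/\lambda.\label{eqn:close}
\end{gather}
Let $Z=B_{5r}\cap\{1/\lambda<u<1-1/\lambda\}$. Since $V(x,u)\ge c\min(u,1-u)^2$, estimate \eqref{eqn:energy} gives $|Z|\le C\lambda^3r^{d-1}$. This yields the bound on $u-\one_E$ in \eqref{eqn:close}. For $x,y\in B_{5r}$,
\[
|u(x)-u(y)|^2\ge(1-4/\lambda)|\one_E(x)-\one_E(y)|-\one_Z(x)-\one_Z(y).
\]
Let $d\mu=\frac\kappa4|z|^{-d-1}dz$ on the shell $\lambda^3\le|z|\le r/\lambda^2$. Its total mass is at most $C\lambda^{-3}$. On this shell we have $K(x,x+z)\ge(1-C/\lambda)\kappa|z|^{-d-1}$ and $\chi(x+z)\ge\chi(x)-\lambda^{-2}$. Using \eqref{eqn:energy} again, we get
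\begin{equation}\label{eqn:mu}
\int\!\!\int_{B_{4r}}|D_z\one_E|\,dx\,d\mu\le C\lambda r^{d-1},\qquad\int\!\!\int\chi|D_z\one_E|\,dx\,d\mu\le I(u)+Cr^{d-1}.
\end{equation}
By Taylor's formula, $|z\cdot\nabla f|\le|D_z\one_E|*\varrho_h+C|z|^2/h^2$. Integration in $\mu$ gives
\[
\sigma(\lambda-5\log\lambda)|\nabla f|\le\int|D_z\one_E|*\varrho_h\,d\mu+\frac Cr .
\]
Since $\chi*\varrho_h\le\chi+\lambda^{-1}\one_{B_{4r}}$, both parts of \eqref{eqn:lower} follow from \eqref{eqn:mu}.

The support of $\mu$ contains at least $c\lambda$ dyadic shells. By \eqref{eqn:mu}, on one of them, say $s\le|z|\le2s$, the mean of $\int_{B_{4r}}|D_z\one_E|$ is at most $Csr^{d-1}$. If $|z|\le s/2$, then $z'$ and $z-z'$ both lie in this shell for a set of $z'$ of measure at least $cs^d$. Hence $\int_{B_{3r}}|D_z\one_E|\le Csr^{d-1}$ for all $|z|\le s/2$. Adding such increments gives $\int_{B_{2r}}|D_z\one_E|\le Chr^{d-1}$ for $|z|\le h$. This completes the proof of \eqref{eqn:close}.

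\smallskip
\emph{Step 3.} Let $q=\sigma\Lambda$ in $B_{r/2}$ and $q=M$ elsewhere. Let $G$ minimize
\[
J(G)=\int(\sigma\chi+\Lambda^2)|D\one_G|+\frac1r\int_{B_{2r}}q\,|u-\one_G|
\]
among the subsets of $B_{2r}$. Since $\chi=1$ in $B_{r/2}$, the set $G$ is a $(\Lambda/r)$-minimizer there. We compare it with the sets $\{f>s\}\cap B_{2r}$ and average over $s\in(0,1)$. The coarea formula, \eqref{eqn:lower} and \eqref{eqn:close} give
\[
J(G)\le I(u)/\lambda+C\Lambda^2r^{d-1}.
\]
On the other hand $\Lambda^2=\lambda^{-1/2}$ is larger than $C/\lambda$, so \eqref{eqn:upper} gives
\[
\frac{I(u)}\lambda\le J(G)-\frac{\sigma\Lambda}r\int_{B_{r/2}}|u-\one_G|+C\Lambda^2r^{d-1}.
\]
Adding the last two inequalities proves the lemma.
\end{proof}

\subsection{Flatness at large scales}
Put $\delta(r)=(\log r)^{-1/(4d)}$.

\begin{prop}\label{prop:flat}
For all large $r$ and all $x\in\Sigma$ there is a unit vector $\nu(x,r)$ such that
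\[
\int_{B_r(x)}\big|u(y)-\one_{\{(y-x)\cdot\nu(x,r)>0\}}\big|\,dy\le C\delta(r)r^d .
\]
\end{prop}

\begin{proof}
Let $F(x,r)$ be the minimum of the left side over all unit vectors, divided by $r^d$. Let $F(r)=\sup_{x\in\Sigma}F(x,r)$.

We first show that $F(r)\to0$. Let $x_j\in\Sigma$ and $r_j\to\infty$. Apply Lemma \ref{lem:approx} at $x_j$ with radius $n_jr_j$, where $n_j\to\infty$ so slowly that $n_j^d(\log r_j)^{-1/4}\to0$. By fact (a) of Section \ref{sec:sets}, a subsequence of $u(x_j+r_j\,\cdot)$ converges in $L^1_{loc}$ to the indicator of a perimeter minimizer in $\R^d$. By \eqref{eqn:density}, this set and its complement both have positive density at $0$. By (b), it is a half-space with $0$ on its boundary.

Now take $r$ large and $x\in\Sigma$. Rescale $B_r(x)$ to $B_1$, and rotate so that the best normal is $e_d$. Fact (c) applies to the rescaled set $G$ of Lemma \ref{lem:approx}. The function $g$ solves a linear equation in divergence form with $C^{1/4}$ coefficients, and the right side is bounded by $\Lambda$. By the interior estimates in \cite[Chapter 8]{GT},
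\[
\|g\|_{C^{1,1/4}(\{|y'|<1/8\})}\le C(\|g\|_{L^1}+\Lambda)\le C(F(r)+\Lambda).
\]
By \eqref{eqn:density} and Lemma \ref{lem:approx}, $\partial G$ meets $B_{C\Lambda^{1/d}}$. So $|g(0)|\le C\Lambda^{1/d}=C\delta(r)$. Using the half-space $\{y_d>\nabla g(0)\cdot y'\}$ in $B_\theta$, with $\theta<1/8$, we find
\[
F(\theta r)\le C\theta^{1/4}F(r)+C_\theta\,\delta(r).
\]
Fix $\theta$ with $C\theta^{1/4}\le1/2$. Since $\delta$ is decreasing, iteration gives $F(r)\le2^{-n}F(\theta^{-n}r)+2C_\theta\delta(r)$. Let $n\to\infty$.
\end{proof}

We record three consequences, valid for large $r$ and $x,x'\in\Sigma$. Comparing both normals with $\nu(x,4r)$, we see that
\begin{equation}\label{eqn:angle}
\angle\big(\nu(x,r),\nu(x',r')\big)\le C\delta(r)\qquad\text{if }|x-x'|\le r\le r'\le2r .
\end{equation}
Next, let $\Phi(t)=|B_1\cap\{y_d>-t\}|-|B_1|/2$. This function is odd, and $\Phi(t)\ge ct$ on $[0,2]$. For $|z|\le2r$,
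\begin{equation}\label{eqn:incr}
r^{-d}\int_{B_r(x)}D_zu=\Phi\big(z\cdot\nu(x,r)/r\big)+O(\delta(r)).
\end{equation}
The third consequence concerns the function $N_\tau$.

\begin{lem}\label{lem:gain}
There is a constant $C_1$ with the following property. Let $r$ be large, $\theta\ge C_1\delta(r)$, $k\in\Z^d$, $0<|k|\le r$, and $u'=u(\cdot+k)$. Let $x\in\R^d$ be such that $k\cdot\nu(x',r)\ge\theta|k|$ for every $x'\in\Sigma$ on the segment $[x,x+k]$. Then
\[
N_\tau(x)\ge c_0\tau\qquad\text{for }\ 0<\tau\le\frac{\theta|k|}{C_1r^2}.
\]
\end{lem}

\begin{proof}
If the segment misses $\Sigma$, then $u(x)$ and $u'(x)$ are both below $\delta_0$ or both above $1-\delta_0$. So $m(x)\ge c_0$, and we are done.

Otherwise let $x'\in\Sigma$ lie on the segment, and choose an integer $n$ with $r\le n|k|\le2r$. We have $-\sum_{j=0}^{n-1}w(\cdot+jk)=D_{nk}u$. If $C_1$ is large, \eqref{eqn:incr} gives $n\int_{B_{3r}(x')}w_-\ge c\theta r^d$. On this ball $K(x,\cdot)\ge cr^{-d-1}$. Thus $N_\tau(x)\ge c\theta|k|/r^2-C\tau$, which is at least $c_0\tau$ if $C_1$ is large.
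\end{proof}

\subsection{The normal does not rotate}

\begin{prop}\label{prop:drift}
If $R$ is large, $x_0\in\Sigma$ and $\sqrt R\le r\le R$, then
\[
\angle\big(\nu(x_0,r),\nu(x_0,R)\big)\le C\delta(R)\log\log R .
\]
\end{prop}

\begin{proof}
Put $\lambda=\log R$, $\delta=\delta(\sqrt R)\le2\delta(R)$ and $\nu_0=\nu(x_0,R)$. If $r\ge R\lambda^{-7}$, it suffices to apply \eqref{eqn:angle} $O(\log\lambda)$ times. Otherwise let
\[
r_j=\max\big(r,\,R\lambda^{-6-2^j}\big),\qquad j\ge0,
\]
and let $n$ be the first index with $r_n=r$. Then $n\le C\log\lambda$, and
\begin{equation}\label{eqn:scales}
r_{j+1}/r_j^2\ge\lambda^6/R\qquad\text{for }j<n.
\end{equation}
Define
\[
\theta_j=\sup\big\{\angle(\nu(x,r_j),\nu_0):\ x\in\Sigma,\ |x-x_0|\le R(1-j/\lambda)\big\}.
\]
By \eqref{eqn:angle}, $\theta_0\le C\delta\log\lambda$. We prove by induction that $\theta_{j+1}\le\theta_j+2C_2\delta$ for $j<n$, where $C_2\ge2C_1$ is a large constant. This keeps all the $\theta_j$ small and implies the proposition.

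Suppose that the step from $j$ to $j+1$ fails. Then there is $x_1\in\Sigma$, with $|x_1-x_0|\le R(1-(j+1)/\lambda)$, such that $\nu_1=\nu(x_1,r_{j+1})$ satisfies $\angle(\nu_1,\nu_0)>\theta_j+2C_2\delta$. In a plane containing $\nu_0$ and $\nu_1$, rotate $\nu_0$ away from $\nu_1$ through the angle $\pi/2-\theta_j-C_2\delta$, and call the result $e$. Then $e\cdot\nu_1\le-\sin(C_2\delta)$, while $e\cdot\nu\ge\sin(C_2\delta)$ for every unit vector $\nu$ with $\angle(\nu,\nu_0)\le\theta_j$. Let $k$ be a lattice point closest to $r_{j+1}e/2$. Since $r_{j+1}\ge\sqrt R$,
\begin{equation}\label{eqn:k}
k\cdot\nu_1\le-\tfrac12C_2\delta|k|,\qquad k\cdot\nu\ge\tfrac12C_2\delta|k|\quad\text{if }\angle(\nu,\nu_0)\le\theta_j .
\end{equation}

We apply Proposition \ref{prop:comp} to $w=u-u(\cdot+k)$, with center $x_1$ and
\[
\tau=\lambda^5/R,\qquad\rho=R/\lambda^3 .
\]
Let $B=B_{R/(2\lambda)}(x_1)$. For $x\in B$, the segment $[x,x+k]$ stays within $R(1-j/\lambda)$ of $x_0$. By \eqref{eqn:k}, Lemma \ref{lem:gain} applies at the scale $r_j$ with $\theta=C_2\delta/2$. Our $\tau$ is admissible there, because of \eqref{eqn:scales} and $\delta\lambda\to\infty$. Hence $N_\tau\ge c_0\tau$ in $B$. Also $\epsilon(\rho)\le C\lambda^4/R\le c_0\tau/2$, and $N_\tau\ge-C$ everywhere. So \eqref{eqn:comp} gives
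\[
\frac{c_0\tau}2\int_B\zeta\,(w-\tau)_+\le C\int_{\R^d\setminus B}e^{-|x-x_1|/\rho}dx\le CR^de^{-\lambda^2/4}.
\]
The right side is smaller than any negative power of $R$, and $\zeta\ge e^{-2}$ on $B_{r_{j+1}}(x_1)$. Therefore
\[
\int_{B_{r_{j+1}}(x_1)}w\le C\tau r_{j+1}^d+1\le\delta r_{j+1}^d .
\]
But $w=-D_ku$, so by \eqref{eqn:incr} and \eqref{eqn:k} the same integral is at least $(cC_2-C)\delta r_{j+1}^d$. This is a contradiction if $C_2$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Apply Proposition \ref{prop:drift} with the radii $R_i=r^{2^i}$, $i\ge1$. Since
\[
\sum_{i\ge1}\delta(R_i)\log\log R_i\le C\delta(r)\log\log r\to0\qquad\text{as }r\to\infty,
\]
the vectors $\nu(x,r)$ converge as $r\to\infty$, uniformly for $x\in\Sigma$. By \eqref{eqn:angle}, the limit $\nu$ does not depend on $x$.

Let $k\in\Z^d$ satisfy $k\cdot\nu>0$, and put $\theta=k\cdot\nu/(2|k|)$. For a fixed large $r$, the hypotheses of Lemma \ref{lem:gain} hold at every $x\in\R^d$. By Corollary \ref{cor:comp}, $u-u(\cdot+k)\le\tau$ for all small $\tau>0$. Thus $u(\cdot+k)\ge u$.

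Finally, let $t>0$. There is a cell $Q+k_0$ on which $u>1-t$. Otherwise uniform continuity would bound $\int(1-u)$ from below on every cell, contrary to Proposition \ref{prop:flat}. Then $u>1-t$ on all the cells $Q+k_0+k$ with $k\cdot\nu>0$, and these cover a half-space $\{x\cdot\nu>M_t\}$. The limit as $x\cdot\nu\to-\infty$ is obtained in the same way.
\end{proof}

\section{Proof of Theorem \ref{thm:2}}\label{sec:liou}
From now on $\alpha\in(0,1)$ is arbitrary and $V$ is periodic in $y$. If $u$ is a minimizer, then so is $u(\cdot+k)-l$ for $(k,l)\in\Z^d\times\Z$.

\subsection{Existence of the frequency}
As in \cite{AL,MS}, we use that the lattice differences $D_k$ commute with the operator. The first lemma adapts the usual iteration of difference quotients, see \cite[Section 5.3]{CC}.

\begin{lem}\label{lem:diff}
There is $b>\alpha$ with the following property. If $|h|\le1$ on $\R^d$ and $h$ is harmonic in $B_r(x)$, then $|D_kh(x)|\le C(|k|/r)^b$ for all $k\in\Z^d$.
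\end{lem}

\begin{proof}
The estimate is trivial for $b=0$. It suffices to show that if it holds for some $b\le\alpha$, then it holds for $b+\gamma/2$.

Let $t=|k|/r<1/16$. The function $D_kh$ is harmonic and bounded by $Ct^b$ in $B_{r/2}(x)$, and it is bounded by $2$ everywhere. Put $\rho=\frac r2t^{b/(2\alpha)}$, so that $\rho\le r/2$ and $|k|/\rho\le2\sqrt t<1/2$. Then
\[
T_{x,\rho}(D_kh)\le Ct^b+C(\rho/r)^{2\alpha}\le Ct^b .
\]
By \eqref{eqn:reg}, $|D_k^2h(x)|\le Ct^{b+\gamma/2}$. For $t\ge1/16$ this bound is trivial. Iterating the identity $D_k=\frac12D_{2k}-\frac12D_k^2$, we get
\[
|D_kh(x)|\le\sum_{j\ge0}2^{-j-1}|D^2_{2^jk}h(x)|\le Ct^{b+\gamma/2},
\]
because $b+\gamma/2<1$.
\end{proof}

\begin{lem}\label{lem:harm}
Let $u=\ell_{\omega_0}+v$ be a minimizer, with $v\in\X$. For each ball $B$ of radius $r$ there is $h\in\X$, harmonic in $B$, such that $|v-h|\le Cr^\alpha$ on $\R^d$.
\end{lem}

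\begin{proof}
Let $e\in H^\alpha(\R^d)$ vanish outside $B$ and satisfy $\E(e,\varphi)=\E(v,\varphi)$ for all test functions that vanish outside $B$. Put $h=v-e$. For $t\ge0$ let $\varphi=(e-t)_+$. Then $\E(v,\varphi)=\E(e,\varphi)\ge\E(\varphi,\varphi)$. So \eqref{eqn:min}, applied to $-\varphi$, gives
\[
\tfrac12\E(\varphi,\varphi)\le(\osc V)\,|\{e>t\}| .
\]
By the Sobolev and H\"older inequalities, the function $Y(t)=\int(e-t)_+$ satisfies
\[
Y(t)\le C|\{e>t\}|^{1+\alpha/d}=C(-Y'(t))^{1+\alpha/d}\qquad\text{for a.e. }t.
\]
Hence $Y(0)\le Cr^{d+\alpha}$, and $Y$ vanishes for $t\ge CY(0)^{\alpha/(d+\alpha)}$. Thus $e\le Cr^\alpha$. The lower bound is proved in the same way.
\end{proof}

\begin{prop}\label{prop:slope}
For each minimizer $u$ there is $\omega\in\R^d$ such that
\[
|D_ku(x)-\omega\cdot k|\le C|k|^\alpha\qquad\text{for all }x\in\R^d,\ k\in\Z^d .
\]
\end{prop}

\begin{proof}
Write $u=\ell_{\omega_0}+v$ and fix $x_0$. Let $h_j$ be given by Lemma \ref{lem:harm} for the ball $B_{2^j}(x_0)$. The difference $h_{j+1}-h_j$ is harmonic in this ball and is bounded by $C2^{j\alpha}$ on $\R^d$. By Lemma \ref{lem:diff},
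\[
|D_k(h_{j+1}-h_j)|\le C|k|^b2^{-j(b-\alpha)}\qquad\text{in }B_{2^{j-1}}(x_0).
\]
The complement of $B_{2^{j-1}}(x_0)$ contributes $O(2^{-j\alpha})$ to $T_{x_0,1}(D_k(h_{j+1}-h_j))$. So $D_kh_j$ converges to a function $g_k$, locally uniformly and in the norm $T_{x_0,1}$. Estimate \eqref{eqn:reg} with $f=0$ passes to the limit. It holds in every ball, for $g_k$ and for all its iterated lattice differences. Summing from an index with $2^j$ comparable to $|k|+|x-x_0|$, we also get
\begin{equation}\label{eqn:gk}
|g_k(x)-D_kv(x)|\le C(|k|+|x-x_0|)^\alpha,
\end{equation}
with $C$ independent of $x_0$. Finally,
\begin{equation}\label{eqn:cocycle}
g_{k+k'}(x)-g_k(x)=g_{k'}(x+k).
\end{equation}

Let $g$ be $g_k$ or one of its iterated differences, and suppose that $T_{0,R}(g)=O(R^\beta)$ as $R\to\infty$, with $0\le\beta\le2\alpha$. This holds for $g_k$ with $\beta=2\alpha$. By \eqref{eqn:reg}, $D_{k'}g=O(R^{\beta-\gamma})$ on $B_{R/4}$. If $\beta<\gamma$, then $D_{k'}g=0$. Otherwise $T_{0,R}(D_{k'}g)=O(R^{\beta-\gamma})$. So all the differences of $g_k$ of some fixed order vanish. By \eqref{eqn:cocycle}, $k\mapsto g_k(x)$ is a polynomial for each $x$.

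By \eqref{eqn:reg}, $v(x)=O(|x|^{2\alpha})$. Since $2\alpha<2$ and $g_0=0$, estimate \eqref{eqn:gk} shows that these polynomials are linear forms. Then \eqref{eqn:cocycle} says that each $g_k$ is periodic. It is therefore bounded, and \eqref{eqn:reg} with $r\to\infty$ shows that it is constant. So $g_k\equiv\omega_1\cdot k$ for some vector $\omega_1$, which by \eqref{eqn:gk} does not depend on $x_0$. Now take $\omega=\omega_0+\omega_1$, and $x=x_0$ in \eqref{eqn:gk}.
\end{proof}

\subsection{Ordering and oscillation}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $\omega$ be given by Proposition \ref{prop:slope}.

(ii) Let $\omega\cdot k<l$. The function $w=u(\cdot+k)-l-u$ is a bounded difference of two minimizers. For a large integer $n$ and all $y$,
\[
\sum_{j=0}^{n-1}w(y+jk)=D_{nk}u(y)-nl\le n(\omega\cdot k-l)+C(n|k|)^\alpha\le-1 .
\]
Integrating over $y\in B_1(x)$, we see that the integral of $w_-$ over $B_{1+n|k|}(x)$ is at least $|B_1|/n$, for every $x$. So $\inf N_0>0$, and Corollary \ref{cor:comp} gives $w\le0$. The case $\omega\cdot k>l$ follows by considering $(-k,-l)$.

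(i) Let $v=u-\ell_\omega$. By (ii), $|D_kv|\le1$ for all $k$. Hence $M=\osc_{\R^d}v\le2+\osc_Qv<\infty$, and $A^\alpha v=-V_2(x,u)$. Applying \eqref{eqn:reg} to $v-v(0)$ in a large ball $B_r$, we get
\[
M\le2+Cr^{-\gamma}\big(M+r^{2\alpha}\|V_2\|_{L^\infty}\big).
\]
We fix $r$ with $Cr^{-\gamma}\le1/2$ and obtain a bound $M_0$ that is independent of $u$ and $\omega$.

(iii) The Birkhoff property follows from (ii). The total ordering is the analogue of Bangert's uniqueness theorem \cite{Bangert87}. Let $u,u'$ be minimizers of frequency $\omega$. By (i), $w=u-u'$ is bounded.

The map $(k,l)\mapsto\theta=\omega\cdot k-l$ is a bijection onto a dense subgroup $\Theta$ of $\R$. On $\Theta$ define
\[
f(\theta)=\int_{Q+k}w_-,\qquad F(\theta)=\int_{Q+k}(u+u'-2l).
\]
By (ii), both $u(\cdot+k)-l$ and $u'(\cdot+k)-l$ are non-decreasing in $\theta$. So $|f(\theta')-f(\theta)|\le F(\theta')-F(\theta)$ for $\theta<\theta'$. Thus $f$ is $1$-periodic, and its variation over a period is at most $2$.

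Suppose that $f\ge c>0$ on $\Theta\cap I$ for some open interval $I$. An irrational rotation returns to $I+\Z$ with bounded gaps, so every point of $\R^d$ is within a bounded distance of some $k$ with $\omega\cdot k\in I+\Z$. Hence $\inf N_0>0$, and $u\le u'$.

Otherwise $f$ has infimum $0$ on every open interval. Between any two points of $\Theta$ we can then insert a point where $f$ is arbitrarily small. The bound on the variation gives
\[
\int_{\R^d}w_-=\sum_{\theta\in\Theta\cap[0,1)}f(\theta)\le2 .
\]
By Corollary \ref{cor:comp}(b), applied to $u'-u$, the function $w$ does not change sign.
\end{proof}

\section{Application to Aubry-Mather theory}\label{sec:app}
Part (i) of Theorem \ref{thm:2} supplies, for minimizers, the oscillation lemma that was missing in \cite{BLV}. With it we can follow Moser's scheme \cite{Moser}.

\begin{thm}\label{thm:3}
Let $0<\alpha<1$ and let $V(x,y+1)=V(x,y)$. For every $\omega\in\R^d$ there is a Birkhoff minimizer of frequency $\omega$. In particular, $A^\alpha u+V_2(x,u)=0$ has a Birkhoff solution with $u-\omega\cdot x\in L^\infty(\R^d)$.
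\end{thm}

\subsection{Rational frequencies}
Let $\omega\in\frac1n\Z^d$. For $n\Z^d$-periodic $v\in H^\alpha_{loc}$ put
\[
\mathcal S_n(v)=\frac14\int_{nQ}\int_{\R^d}|v(x)-v(y)|^2K\,dy\,dx+\int_{nQ}V(x,\ell_\omega+v)\,dx .
\]
This functional is unchanged when an integer is added to $v$, so the direct method provides a minimum point. We have
\begin{multline*}
\mathcal S_n(\min(v,v'))+\mathcal S_n(\max(v,v'))\\
=\mathcal S_n(v)+\mathcal S_n(v')-\int_{nQ}\int_{\R^d}(v-v')_+(x)\,(v-v')_-(y)\,K\,dy\,dx .
\end{multline*}
Hence any two minimum points are ordered. If $v$ is one of them, so is $v(\cdot+k)+\omega\cdot k-l$. Therefore $u=\ell_\omega+v$ is Birkhoff.

A minimum point of $\mathcal S_{jn}$ is ordered with its translates by $n\Z^d$ and has the same mean as they do. So it is $n\Z^d$-periodic. It follows that $v$ minimizes $\mathcal S_{jn}$ for every $j\ge1$. Given a test function $\varphi$, let $\varphi_j=\sum_{k\in\Z^d}\varphi(\cdot+jnk)$. For large $j$,
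\[
0\le\mathcal S_{jn}(v+\varphi_j)-\mathcal S_{jn}(v)=\E(v,\varphi)+\frac12\E(\varphi_j,\varphi)+\int\big(V(x,u+\varphi)-V(x,u)\big).
\]
By \eqref{eqn:K1}, $\E(\varphi_j,\varphi)\to\E(\varphi,\varphi)$. So $u$ is a minimizer, and its frequency is $\omega$.

\subsection{Irrational frequencies}
Let $\omega_j\to\omega$ be rational vectors, and let $u_j=\ell_{\omega_j}+v_j$ be the minimizers just constructed. After subtracting integers, Theorem \ref{thm:2}(i) gives $|v_j|\le M_0+1$. By \eqref{eqn:reg}, a subsequence converges locally uniformly to a bounded function $v$. Testing the equation with $\eta^2v_j$, where $\eta$ is a cutoff function, bounds $v_j$ in $H^\alpha_{loc}$. Hence $v\in\X$ and $\E(v_j,\varphi)\to\E(v,\varphi)$ for every test function. Since $\ell_\omega$ is linear in $\omega$, the functions $u_j$ converge locally uniformly to $u=\ell_\omega+v$. Both \eqref{eqn:min} and the Birkhoff property pass to the limit. This proves Theorem \ref{thm:3}. \qed

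\end{document}
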